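\documentclass[11pt]{article}
\usepackage{geometry}
\usepackage[parfill]{parskip}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\one}{\mathbf 1}
\newcommand{\F}{\mathbb F}
\newcommand{\Ex}{\mathbb E}
\newcommand{\KL}{D_{\mathrm{KL}}}
\newcommand{\bX}{\mathbf X}
\newcommand{\bC}{\mathbf C}
\newcommand{\bV}{\mathbf V}
\newcommand{\cA}{\mathcal A}
\newcommand{\eps}{\varepsilon}

\title{Structure in sets of arbitrary additive energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A set of size $M$ always has $M^2$ additive quadruples. Bateman and Katz described the sets with $M^{2+\tau}$ quadruples that are additively nonsmoothing. We prove a structural theorem with no smoothing hypothesis, for every $\tau>0$ and in every abelian group. The blocks have the same exponents as theirs, and are made of translates of one set of polylogarithmic dimension. In $\F_2^n$ this set is a subspace of polynomial size. The main tool also gives an essentially optimal form of the lemmas of Chang and Bloom on large spectra.
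\end{abstract}

\section{Introduction}

In this paper we find structure in every set whose additive energy exceeds the trivial bound by a power. Throughout, $Z$ is an abelian group, and $C$ denotes an absolute constant which may change from line to line. Two definitions are needed for the statement.

\begin{definition}
For a finite set $\Delta\subseteq Z$, the \emph{energy} $E_{2m}(\Delta)$ is the number of solutions of $a_1+\dots+a_m=a_{m+1}+\dots+a_{2m}$ with all $a_i\in\Delta$.
\end{definition}

\begin{definition}
A finite set $\Lambda\subseteq Z$ is \emph{dissociated} if its subsets have distinct sums. The \emph{dimension} $\dim W$ of a set $W$ is the largest size of a dissociated subset of $W$.
\end{definition}

A set of dimension $t$ consists of combinations of $t$ fixed elements with coefficients $0,\pm1$. In $\F_2^n$ the dimension is that of the linear span.

Suppose $|\Delta|=M$ and $E_4(\Delta)=M^{2+\tau}$. Bateman and Katz \cite{BK1,BK2} call $\Delta$ nonsmoothing if $E_8(\Delta)$ is close to its least possible value $M^{4+3\tau}$. Under mild further assumptions, they find in such a set blocks $(X+H)\cap\Delta$ of size about $M^{1-\alpha}$. Here $X$ has size about $M^{1-\tau-2\alpha}$, and $H$ has size about $M^{\tau+\alpha}$ and small doubling. In their work on cap sets, the small doubling serves to place $H$ in a space of low dimension. Our main result is that blocks of low dimension are always present.

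\begin{theorem}\label{main}
For every $\eps>0$ there is $C_\eps$ with the following property. Let $\Delta\subseteq Z$ have size $M\ge2$, and write $E_4(\Delta)=M^{2+\tau}$. Then there are $\alpha\ge0$ and sets $W,X\subseteq Z$ with
\[
\dim W\le C_\eps(\log 2M)^C,\qquad |X|\le C_\eps M^{1-\tau-2\alpha+\eps},\qquad |(X+W)\cap\Delta|\ge M^{1-\alpha}.
\]
If $Z=\F_2^n$, then $W$ may be taken to be a subspace with $|W|\le M^{C_\eps}$.
\end{theorem}

In particular, some translate of $W$ contains at least $C_\eps^{-1}M^{\tau+\alpha-\eps}$ points of $\Delta$. If all large subsets of $\Delta$ have comparable energy, as is assumed in \cite{BK2}, then blocks may be removed one after another until half of $\Delta$ is used up. What we give up is the bound $M^{\tau+\alpha}$ on the size of $W$. Section \ref{examples} shows that this is unavoidable, and that the factor $M^\eps$ cannot be replaced by a power of $\log M$.

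When $\tau$ is close to $1$, one can combine the Balog--Szemer\'edi--Gowers theorem with the theorem of Gowers, Green, Manners and Tao \cite{GGMT} in $\F_2^n$. This loses a power of $M^{1-\tau}$, and says nothing for small $\tau$. The structural theorems that descend from \cite{BK1}, such as those of Shkredov \cite{Sh} and of Bloom and Sisask \cite{BS}, assume that some inequality between energies is nearly sharp. The result closest to ours is due to Cohen and Zakharov \cite{CZ}. They show that a set in $\F_2^n$ with $|\Delta+\Delta|\le M^{2-\tau}$ has polynomially large intersections with cosets of a subspace of polynomial size. Their hypothesis is much stronger than ours. It says that a typical sum has many representations, whereas the energy may be carried by a polynomially small fraction of all pairs. Most of our work goes into bridging that gap.

The main tool is an inverse theorem for measures. For finitely supported $f$ on $Z$ we write $\widehat f(\xi)=\sum_xf(x)\xi(x)$, and we give the dual group its Haar probability measure.

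\begin{theorem}\label{measure}
Let $\omega$ be a finitely supported probability measure on $Z$, let $m\ge1$ be an integer, and suppose $\|\widehat\omega\|_{2m}\ge\eta>0$.
\begin{enumerate}
\item[(i)] There is a set $W$ with $\omega(W)\ge\eta^2/21$ and $\dim W\le Cm(\log(e/\eta))^C$.
\item[(ii)] If $Z=\F_2^n$ and $0<\eps\le1$, there is an affine subspace of measure at least $\eta^{2+\eps}$ whose affine dimension is at most $(2m/\eps)^C\log(1/\eta)$.
\end{enumerate}
\end{theorem}

We record two consequences. If $A$ is a subset of a finite abelian group, its $\eta$-spectrum is the set of characters $\gamma$ with $|\sum_{a\in A}\gamma(a)|\ge\eta|A|$.

\begin{corollary}\label{spectrum}
If $A$ has density $\delta$, then every subset $\Gamma$ of its $\eta$-spectrum contains a set $\Gamma'$ with
\[
|\Gamma'|\ge\eta^2|\Gamma|/60,\qquad \dim\Gamma'\le C\log(e/\delta)\,(\log(e/\eta))^C.
\]
\end{corollary}

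Chang \cite{Ch} proved that the whole spectrum has dimension $O(\eta^{-2}\log(e/\delta))$. Bloom \cite{Bl}, building on \cite{BK1}, proved that a proportion $\gg\eta$ of it is generated by $O(\eta^{-1}\log(e/\delta))$ elements. Applying Corollary \ref{spectrum} repeatedly, we capture any proportion $\rho\in[\eta^2,1/2]$ in dimension $\rho\eta^{-2}$, up to the same logarithms. This trade-off is best possible.

\begin{corollary}\label{twosets}
Let $A,B\subseteq Z$ be finite and nonempty. If $a+b=a'+b'$ has at least $|A|^2|B|/K$ solutions with $a,a'\in A$ and $b,b'\in B$, then there is $A'\subseteq A$ with
\[
|A'|\ge|A|/(60K),\qquad \dim A'\le C\log(e|B|)\,(\log eK)^C.
\]
\end{corollary}

Shkredov and Yekhanin \cite{SY} obtained a larger subset, but of dimension $O(K\log|B|)$. For $B=A$, Schoen and Shkredov \cite{SS} obtained size $\gg|A|/K^{25/8}$ and dimension $O(K^{7/8}\log|A|)$. We have not tried to optimize our exponents $C$, which are large.

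Two results are used without proof. The first is Rudin's inequality; see \cite[Section 5.7]{Ru}.

\begin{lemma}\label{rudin}
If $\Lambda$ is dissociated, then $\|\widehat{\one_\Lambda}\|_{2k}\le C\sqrt{k|\Lambda|}$ for all $k\ge1$.
\end{lemma}

The second is the entropy form of the theorem of Cohen and Zakharov \cite{CZ}, which rests on \cite{GGMT}. We need it only for the assertions special to $\F_2^n$. From now on $H$ denotes Shannon entropy, and $\pi_V$ is the quotient map by $V$.

\begin{lemma}\label{cz}
For every $\delta>0$ there is $K_0$ such that, if $Y,Y'$ are independent and identically distributed in $\F_2^n$, then some subspace $V$ satisfies
\[
\dim V\le K_0H(Y),\qquad H(\pi_VY+\pi_VY')\ge2H(\pi_VY)-\delta H(Y).
\]
\end{lemma}

\section{Examples}\label{examples}

The two nonsmoothing examples of \cite{BK2} give the two ends of the range of $\alpha$. A union of $M^{1-\tau}$ independent cosets of a subspace of size $M^\tau$ has $\alpha=0$. A union of $M^{(1-\tau)/2}$ independent subspaces of equal size has $\alpha=(1-\tau)/2$. In neither case can the exponent of $|X|$ in Theorem \ref{main} be lowered.

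For a smoothing example, fix $0<\tau<1$ and let $\Delta$ be a random set of $M$ points in a binary vector space of size about $M^{2-\tau}$. Then $E_4(\Delta)\gg M^{2+\tau}$. There are only $\exp(O(\log^2M))$ affine subspaces, so with high probability each affine subspace $\cA$ contains $O(|\cA|M^{\tau-1}+\log^2M)$ points of $\Delta$. Thus no large piece of $\Delta$ is dense in a coset, and $W$ must be allowed to be much larger than the pieces it cuts out.

The next example explains the loss $M^\eps$. Put
\[
P(W)=|\{(a,a')\in\Delta^2: a-a'\in W\}|.
\]
Let $n=t(t+1)$ and $\Delta=\{e_1,\dots,e_n\}^j\subseteq(\mathbb Q^n)^j$. Then $M=n^j$ and $E_4(\Delta)=(2n^2-n)^j\ge(3/2)^jM^2$. Let $V$ be a subspace of linear dimension at most $t$. Let $V_i$ consist of the $i$th components of those vectors of $V$ whose earlier components vanish, and let $t_i$ be its linear dimension, so that $\sum t_i\le t$. At most $n+t_i(t_i+1)$ pairs of basis vectors have their difference in $V_i$. By Cauchy--Schwarz the same holds for each coset of $V_i$. Choosing one component at a time gives
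\[
P(V)\le\prod_i\big(n+t_i(t_i+1)\big)\le eM.
\]
Hence $|(X+V)\cap\Delta|^2\le eM|X|$ for all $X$, and Theorem \ref{main} must lose a factor $(3/2)^j/e$ if $\dim W\le t$. Taking $t$ to be a large fixed power of $j$, we see that any polylogarithmic bound on the dimension forces a loss $\exp(c\log M/\log\log M)$.

Finally, let $\omega$ be uniform on a dissociated set of size $M$. Then $\|\widehat\omega\|_2^2=1/M$, and a set of dimension $t$ has measure at most $t/M$. So the exponent $2$ in Theorem \ref{measure} is sharp. It is sharp in Corollary \ref{spectrum} too, since the majority set in $\F_2^n$ has all $n$ coordinate characters in its $\eta$-spectrum with $\eta\gg n^{-1/2}$.

\section{A reduction to counting pairs}

We will deduce Theorem \ref{main} from the following statement about all the energies.

\begin{theorem}\label{pairs}
For every $\eps>0$ there is $C_\eps$ such that, for every $\Delta\subseteq Z$ of size $M\ge2$ and every $m\ge1$, some set $W$ satisfies
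\[
\dim W\le(2m)^{C_\eps}(\log2M)^C,\qquad P(W)\ge\tfrac1{42}M^{-\eps}E_{2m}(\Delta)^{1/m}.
\]
If $Z=\F_2^n$, then $W$ may be taken to be a subspace of dimension at most $(2m)^{C_\eps}\log M$.
\end{theorem}

Recall that $E_{2m}(\Delta)=\|\widehat{\one_\Delta}\|_{2m}^{2m}$. We will often use H\"older's inequality in this form: if $0\le\varphi\le R$ and $\int\varphi=1$, then
\begin{equation}\label{holder}
\Big(\int|F|\varphi\Big)^2\le\int|F|^2\varphi\le R^{1/m}\|F\|_{2m}^2.
\end{equation}

Theorem \ref{pairs} has a converse. Let $\Lambda$ be a maximal dissociated subset of $W$, of size $t\ge1$. The characters within $1/(2t)$ of $1$ on $\Lambda$ form a set of measure at least $(13t)^{-t}$. Let $\varphi$ be the density of the quotient of two independent random characters from this set. Its Fourier coefficients are nonnegative, and are at least $1/4$ on $W$. So \eqref{holder} gives
\[
P(W)\le4(13t)^{t/m}E_{2m}(\Delta)^{1/m}.
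\]
Thus, up to factors $M^{o(1)}$, the normalized energies of order $M^{o(1)}$ measure exactly how many differences can be placed in a set of dimension $M^{o(1)}$.

\begin{proof}[Proof of Theorem \ref{main} from Theorem \ref{pairs}]
Taking $\varphi=|\widehat{\one_\Delta}|^2/M$ in \eqref{holder} gives $E_{2m}(\Delta)^{1/m}\ge M^{1+\tau-1/m}$. With $m=\lceil1/\eps\rceil$ we obtain $W$ such that $P(W)\ge M^{1+\tau-2\eps}/42$. We may replace $W$ by $W\cup(-W)\cup\{0\}$, which has the same dimension.

Repeatedly choose the translate of $W$ containing the most remaining points of $\Delta$, and remove those points. Let $s_1\ge s_2\ge\cdots$ be the numbers removed. Step $j$ destroys at most $2s_j^2$ of the pairs counted by $P(W)$, so $\sum s_j^2\ge P(W)/2$. Put $B_j=s_1+\dots+s_j$. Since $s_j\le B_j/j$, some $j$ has
\[
\frac{B_j^2}{j}\ge\frac{P(W)}{2(1+\log M)}.
\]
Let $X$ consist of the first $j$ translations, define $\alpha$ by $B_j=M^{1-\alpha}$, and replace $\eps$ by $\eps/3$.
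\end{proof}

\begin{proof}[Proof of the corollaries from Theorem \ref{measure}]
For Corollary \ref{spectrum}, let $\omega$ be uniform on $\Gamma$. For suitable phases $c_\gamma$, the function $F=\sum\omega(\gamma)c_\gamma\gamma$ has average at least $\eta$ on $A$. Expanding the even power shows that $\|F\|_{2m}\le\|\widehat\omega\|_{2m}$. By \eqref{holder} with $\varphi=\one_A/\delta$ and $m=\lceil\log(e/\delta)\rceil$, we get $\|\widehat\omega\|_{2m}^2\ge\eta^2/e$. For Corollary \ref{twosets}, take $\omega$ uniform on $A$, $\varphi=|\widehat{\one_B}|^2/|B|$ and $m=\lceil\log(e|B|)\rceil$, to get $\|\widehat\omega\|_{2m}^2\ge1/(eK)$. In both cases apply Theorem \ref{measure}(i).
\end{proof}

Here is the plan for the remaining sections. A large norm $\|\widehat\omega\|_{2m}$ supplies a random tuple whose sum has small entropy, but whose coordinates may be strongly correlated. We choose a tuple that maximizes a score in which correlation and the entropy of the sum both carry a price, and the prices are among the variables. A reflection inequality (Section \ref{reflection}) shows that the first half of this tuple is almost as good as the whole. Conditioning that half then shows that the prices must be high (Section \ref{extremal}). This leads to Theorem \ref{measure} in Sections \ref{lowdim} and \ref{subspaces}. For Theorem \ref{pairs} we need many pieces that share the same $W$. We find one function for which many differences of $\Delta$ are approximate periods (Sections \ref{decorrelation} and \ref{alignment}), and apply Theorem \ref{measure} to those differences.

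The strategy of optimizing an entropy functional and testing the optimizer against sums and fibres comes from \cite{GGMT}, and has roots in \cite{KK}. Fibres over long sums are used in \cite{Ra}. Reducing correlation by conditioning on extra coordinates is a known device; see \cite{RT}.

\section{Exchangeable tuples}

All random variables take finitely many values. We write $I$ for mutual information and $\KL$ for relative entropy. Besides the chain rule, we use submodularity,
\begin{equation}\label{submod}
H(A,B)+H(F)\le H(A)+H(B)\quad\text{if each of $A$ and $B$ determines $F$,}
\end{equation}
and the fact that $\KL(\mu\|\omega)\ge\log(1/\omega(W))$ when $\mu$ is supported on $W$.

\begin{definition}
A \emph{tuple} of length $k$ is an exchangeable sequence $\bX=(X_1,\dots,X_k)$ of random elements of $Z$. Its \emph{marginal} $\mu$ is the law of $X_1$. For $0\le n\le k$ we put
\[
S_n=X_1+\dots+X_n,\qquad h_n=H(S_n),\qquad T_n=nH(\mu)-H(X_1,\dots,X_n).
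\]
We drop the subscript when $n=k$, and call $T$ the \emph{correlation} of the tuple.
\end{definition}

We have $T_n=\sum_{i\le n}I(X_i;X_{<i})$. By exchangeability the summands are nondecreasing, and hence so is $T_n/n$. A sequence whose coordinates all have law $\mu$ becomes a tuple when it is randomly permuted. This preserves $\mu$ and $h$, and does not increase $T$.

Suppose $(X_1,\dots,X_n)$ is still exchangeable after conditioning on a variable $\Theta$, and put $t=I(X_1;\Theta)$. Marking the data of the conditioned tuples by primes and averaging over $\Theta$, we have
\begin{equation}\label{cond}
\Ex\KL(\mu'\|\omega)=\KL(\mu\|\omega)+t,\qquad \Ex T'=T_n+I(X_{\le n};\Theta)-nt,\qquad \Ex h'\le h_n.
\end{equation}

The quantity $2T+h$ links tuples with norms.

\begin{lemma}\label{basic}
\begin{enumerate}
\item[(a)] Every tuple satisfies $\|\widehat\mu\|_{2k}^{2k}\ge e^{-(2T+h)}$.
\item[(b)] For every $\omega$ and $m$ there is a tuple of length $m$ with
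\[
2m\KL(\mu\|\omega)+2T+h=-2m\log\|\widehat\omega\|_{2m}.
\]
\item[(c)] Every tuple satisfies $\sum_iI(X_i;S_{i-1})\le T$, $\sum_iI(X_i;S_i)\le T+h$, and $h_n\le T+h$ for all $n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\bX'$ be a conditionally independent copy of $\bX$ given $S$. Then
\begin{equation}\label{double}
H(\bX,\bX')=2H(\bX)-h=2kH(\mu)-(2T+h).
\end{equation}
So the law of $(\bX,\bX')$ has relative entropy $2k\KL(\mu\|\omega)+2T+h$ with respect to $\omega^{\otimes2k}$. It is supported on the event that the two sums agree, which has $\omega^{\otimes2k}$-measure $\|\widehat\omega\|_{2k}^{2k}$. Taking $\omega=\mu$ gives (a). For (b), take $k=m$ and let $(\bX,\bX')$ have the law $\omega^{\otimes 2m}$ conditioned on this event.

The first bound in (c) holds because $I(X_i;S_{i-1})\le I(X_i;X_{<i})$. For the second,
\[
\sum_iI(X_i;S_i)\le\sum_iI(X_i;S,X_{>i})=kH(\mu)-H(\bX\mid S)=T+h.
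\]
For the third, $h\ge H(S_n\mid X_{>n})\ge h_n-I(X_{\le n};X_{>n})\ge h_n-T$.
\end{proof}

\section{Reflection}\label{reflection}

This section shows that if an initial segment of a tuple is worse than the whole, then some longer tuple is better. With $a=2$ and $b=1$, the lemma is an entropy version of the Cauchy--Schwarz inequality $E_{2k}^2\le E_{2n}E_{4k-2n}$. We need the fact that it survives when correlation is given a higher price.

\begin{lemma}\label{reflect}
Let $\bX$ be a tuple of length $k$, let $1\le n\le k$, and let $a\ge2b\ge0$. There is a tuple of length $2k-n$, with the same marginal, whose data $T^*,h^*$ satisfy
\[
aT^*+bh^*\le2(aT+bh)-(aT_n+bh_n).
\]
\end{lemma}

\begin{proof}
Let $\bC=(X_{n+1},\dots,X_k)$, and let $\bC'$ be a conditionally independent copy of $\bC$ given $S_n$. Write $\Sigma$ for the sum of the coordinates, so that $S=S_n+\Sigma\bC$, and put $S'=S_n+\Sigma\bC'$. Sample $\bX^*$ from the law of $\bX$ given $S$, independently of everything else given $S$. The new tuple is a random permutation of $(\bX^*,\bC')$. Put
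\[
u=H(\bC'\mid S)=H(\bC\mid S'),\qquad v=H(\bC\mid S_n).
\]
Then $u\ge H(\bC'\mid S_n,\bC)=v$.

The sum of the new tuple is $S+\Sigma\bC'=S'+\Sigma\bC$. It is therefore determined by each of $(S,\bC')$ and $(S',\bC)$, and these two pairs together are equivalent to $(S_n,\bC,\bC')$. By \eqref{submod},
\[
h^*\le2(h+u)-(h_n+2v)=2h-h_n+2(u-v).
\]
Also $H(\bX^*,\bC')=H(\bX)+u$, and $v\ge H(\bC\mid X_{\le n})=(k-n)H(\mu)-T+T_n$. Hence
\[
T^*\le T+(k-n)H(\mu)-u\le2T-T_n-(u-v).
\]
Combining the two bounds, the term $u-v$ appears with coefficient $2b-a\le0$.
\end{proof}

\section{Extremal tuples}\label{extremal}

We now show that $2T+h$ can be made as small as we like compared with the length of the tuple. The length grows only polynomially, and the marginal stays at the right distance from $\omega$.

\begin{proposition}\label{key}
Suppose $\|\widehat\omega\|_{2m}\ge e^{-\lambda}$. Let $\sigma>0$ and $B\ge1$, and put $L=2\lambda+2\sigma$ and $C_1=200000$. There is a tuple with
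\[
k\le m(BL^2/\sigma^2)^{C_1},\qquad \KL(\mu\|\omega)\le L,\qquad 2T+h\le2Lk/B.
\]
\end{proposition}

\begin{proof}
Put $p=1/200$ and $q=p/1000=1/C_1$. Consider a tuple with values in the support of $\omega$, together with parameters $\theta\in[0,1]$ and $b\in[1,B]$. Write $a=(2+\theta)b$. Define the \emph{margin} $g$ and the \emph{score} $\Psi$ by
\[
g=L-\KL(\mu\|\omega)-\frac{aT+bh}{k},\qquad \Psi=b\,\theta^pk^{-q}g.
\]
The tuple of Lemma \ref{basic}(b) has $T\le\lambda m$. With $b=1$ and $\theta=\sigma/L$ it has margin at least $\sigma$, and so score at least $\sigma^2m^{-q}/L$. Every score is at most $BLk^{-q}$. For each $k$ the score is a continuous function on a compact set, so it has a global maximum.

Fix a maximizer. Then $g>0$, $\theta>0$, and $k$ satisfies the stated bound. Since $g>0$, it is enough to prove that $b>B/2$.

We first record two consequences of maximality. Lowering $\theta$ does not raise the score, and differentiating gives
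\begin{equation}\label{foc}
\theta bT\le pgk.
\end{equation}
Next, keep $\theta$ and $b$ fixed. Every tuple of length at most $k$ has margin at most $g$, and every tuple of length at most $2k$ has margin at most $2^qg\le(1+q)g$. Let $g_n$ be the margin of $(X_1,\dots,X_n)$. Lemma \ref{reflect} gives $(2k-n)(1+q)g\ge2kg-ng_n$. Hence
\begin{equation}\label{linear}
ng-2qgk\le ng_n\le ng\qquad(1\le n\le k).
\end{equation}

\begin{claim}
We have $\theta>10/11$.
\end{claim}

\begin{proof}[Proof of Claim]
Suppose not. If $k=1$ then $T=0$, and raising $\theta$ raises the score. So let $k\ge2$ and $n=\lfloor k/2\rfloor\ge k/3$. We will produce a random tuple of length $n$ whose margin $g'$ and correlation $T'$ satisfy
\begin{equation}\label{child}
\Ex g'\ge g_n,\qquad \frac{\Ex T'}n\le\frac45\cdot\frac Tk.
\end{equation}
If $T_n\le\frac25T_{2n}$, we take $(X_1,\dots,X_n)$ itself. Otherwise we condition it on $\Theta=(X_{n+1},\dots,X_{2n})$. In \eqref{cond} we then have $I(X_{\le n};\Theta)=T_{2n}-2T_n$ and $t=I(X_{n+1};X_{\le n})\ge T_n/n$. Therefore
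\[
nt+\Ex T'=T_{2n}-T_n\le\tfrac32T_n,\qquad \Ex T'\le\tfrac12T_n.
\]
As $a\ge2$, it follows that $nt+a\Ex T'\le\frac32T_n+\frac{a-1}2T_n\le aT_n$. This proves \eqref{child}.

Now replace $\theta$ by $1.1\theta$. By \eqref{foc}, \eqref{linear} and \eqref{child}, the expected margin is at least $(1-6q-0.08p)g$. Since $n\le k$, some outcome multiplies the score by at least
\[
1.1^p(1-0.086p)\ge(1+0.095p)(1-0.086p)>1,
\]
a contradiction.
\end{proof}

\begin{claim}
We have $b>B/2$.
\end{claim}

\begin{proof}[Proof of Claim]
Suppose not. By the previous claim and \eqref{foc}, $bT\le1.1pgk$ and $aT\le3.2pgk$. Put $y=(aT+bh)/k$. Then \eqref{linear} says that $0\le aT_n+bh_n-ny\le2qgk$, and so
\[
-3.2pgk\le bh_n-ny\le2qgk\qquad(0\le n\le k).
\]
Comparing $n=\lfloor k/2\rfloor$ with $n=k$, we find $n$ with $k/2<n\le k$ and
\[
b(h_n-h_{n-1})\ge y-7pg.
\]
Condition $(X_1,\dots,X_n)$ on $\Theta=S_n$. The conditioned tuples have $h'=0$. In \eqref{cond} we have $t=h_n-H(S_{n-1}\mid X_n)\ge h_n-h_{n-1}$, and thus
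\[
b\,\Ex T'=b(T_n+h_n-nt)\le1.1pgk+2qgk+7pgn\le10pgn.
\]
Since $T'\ge0$, we also have $nt\le T_n+h_n\le aT_n+bh_n$. With parameters $\theta$ and $2b$, the expected margin is therefore at least
\[
g_n-6b\,\Ex T'/n\ge(1-4q-60p)g>g/2.
\]
Some outcome has a larger score than the maximizer, a contradiction.
\end{proof}

This proves the proposition.
\end{proof}

\section{Finding a set of small dimension}\label{lowdim}

Once the norm of $\widehat\mu$ is close to $1$, we can finish by removing dissociated sets. This step is an argument of Bourgain \cite{Bo}, used in the same way in \cite{SY}.

\begin{proof}[Proof of Theorem \ref{measure}(i)]
Apply Proposition \ref{key} with $\lambda=\log(1/\eta)$, $\sigma=1$ and $B=20L^2$. Then $k\le m(20L^4)^{C_1}$, and Lemma \ref{basic}(a) gives
\[
\|\widehat\mu\|_{2k}\ge1-\frac1{20L}.
\]
By Lemma \ref{rudin} there is an integer $D\le Ck$ such that the uniform measure $u$ on any dissociated set of size $D$ has $\|\widehat u\|_{2k}\le1/2$.

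Start with $\mu$. As long as the support of the current measure contains a dissociated set of size $D$, subtract the largest multiple of the uniform measure on that set which leaves a nonnegative measure. The support shrinks each time, so we end with a measure supported on a set $W$ with $\dim W<D$. If the total mass removed is $s$, the triangle inequality gives $\|\widehat\mu\|_{2k}\le1-s/2$. Hence $\mu(W)\ge1-1/(10L)$.

Applying the data processing inequality to the indicator of $W$, we get
\[
L\ge\KL(\mu\|\omega)\ge\mu(W)\log\frac1{\omega(W)}-\log2.
\]
Since $L\ge2$, this gives $\log(1/\omega(W))\le L+1$. That is, $\omega(W)\ge e^{-3}\eta^2$.
\end{proof}

\section{Finding a subspace}\label{subspaces}

Here we prove Theorem \ref{measure}(ii). All groups in this section are finite vector spaces over $\F_2$. Lemma \ref{cz} requires exact independence, which Proposition \ref{key} does not provide. We therefore apply it to $Y$ conditioned on $X$, and then weaken the dependence of the resulting subspace on $X$. Given a pair $(X,Y)$, we write $Y_1,Y_2$ for conditionally independent copies of $Y$ given $X$.

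\begin{lemma}\label{fold}
For every $\delta\in(0,1)$ there is $K$ with the following property. For every pair $(X,Y)$ there is a random subspace $V$, independent of $Y$ given $X$, such that $I(X;V)\le KI(X;Y)$, $\Ex\dim V\le KH(Y)$, and
\[
H(Y_1\mid Y_1+Y_2,X)\le2\big[H(Y\mid X)-H(\pi_VY\mid X,V)\big]+5\delta H(Y)+KI(X;Y).
\]
\end{lemma}

\begin{proof}
Let $V_x$ be the subspace given by Lemma \ref{cz} for the law of $Y$ given $X=x$. Then $\Ex\dim V_X\le K_0H(Y)$. The left side of the desired inequality equals $2H(Y\mid X)-H(Y_1+Y_2\mid X)$, which is at most
\[
2\big[H(Y\mid X)-H(\pi_{V_X}Y\mid X)\big]+\delta H(Y).
\]
So it suffices to arrange that
\begin{equation}\label{round}
H(\pi_VY\mid X,V)\le H(\pi_{V_X}Y\mid X)+2\delta H(Y)+I(X;Y)/\delta.
\end{equation}
Let $X,X_1,X_2,\dots$ be independent and identically distributed given $Y$. Put $U_j=V_{X_1}+\dots+V_{X_j}$ and $f(j)=H(\pi_{U_j}Y\mid X_1,\dots,X_j)$. Since $f(0)=H(Y)$, some $j\le1/\delta$ has $f(j)-f(j+1)\le\delta H(Y)$. Write $U=U_j$ and $\Xi=(X,X_1,\dots,X_j)$. By \eqref{submod},
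\begin{align*}
H(\pi_{U\cap V_X}Y\mid\Xi)&\le H(\pi_UY\mid\Xi)+H(\pi_{V_X}Y\mid\Xi)-H(\pi_{U+V_X}Y\mid\Xi)\\
&\le f(j)+H(\pi_{V_X}Y\mid X)-f(j+1)\\
&\le H(\pi_{V_X}Y\mid X)+\delta H(Y).
\end{align*}
Let $r=\lceil K_0/\delta\rceil$. Sample $U^{(1)},\dots,U^{(r)}$ afresh from the law of $U$ given $X$, and let $V$ be their sum. Then $I(X;V)\le rI(X;U)\le rI(X;Y)$ and $\Ex\dim V\le rjK_0H(Y)$.

Given $X$, the $r+1$ spaces $U\cap V_X$ and $U^{(i)}\cap V_X$ are independent and identically distributed subspaces of $V_X$. On average, each adds at most $\dim V_X/(r+1)$ to the dimension of the sum of the others. So adding $U\cap V_X$ to $V$ raises its dimension by at most $\delta H(Y)$ on average, and
\[
H(\pi_VY\mid\Xi,V)\le H(\pi_{U\cap V_X}Y\mid\Xi)+\delta H(Y).
\]
Dropping $X_1,\dots,X_j$ from the conditioning on the left costs at most $I(Y;X_1,\dots,X_j\mid X)\le jI(X;Y)$. This proves \eqref{round}.
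\end{proof}

Define $\rho(X,Y)=I(X;Y)+I(X;X+Y)$. The next lemma divides the entropy of $Y$ by any chosen constant, up to an error proportional to $\rho$, while at most doubling $\rho$.

\begin{lemma}\label{shrink}
For every $\delta\in(0,1)$ there is $K$ with the following property. For every pair $(X,Y)$, with $\rho=\rho(X,Y)$, there are a variable $\Theta$, a subspace $V$ determined by $\Theta$, and a variable $Y^+$ in the quotient by $V$, such that
\begin{gather*}
I(X;\Theta)\le K\rho,\qquad \Ex\dim V\le KH(Y),\\
\rho(\pi_VX,Y^+\mid\Theta)\le2\rho,\qquad H(Y^+\mid\Theta)\le\delta H(Y)+K\rho.
\end{gather*}
\end{lemma}

\begin{proof}
Apply Lemma \ref{fold} $\lceil1/\delta\rceil$ times. Each time, condition on the subspaces already chosen, and replace $Y$ by its image in the quotient by them. All these subspaces are sampled from $X$ and fresh randomness, so on average neither $I(X;Y)$ nor $H(Y)$ increases. The bracketed terms telescope, so one of them is at most $\delta H(Y)$. Stop just before that application. Let $\Theta_0$ list the subspaces chosen so far, and let $\pi=\pi_V$ be the total quotient map. With constants depending on $\delta$, we have $I(X;\Theta_0)=O(\rho)$, $\Ex\dim V=O(H(Y))$, and
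\[
H(\pi Y_1\mid\pi Y_1+\pi Y_2,X,\Theta_0)\le7\delta H(Y)+O(\rho),
\]
where $\Theta_0,Y_1,Y_2$ are independent given $X$.

Put $Y^+=\pi Y_1$ and $\Theta=(\Theta_0,\pi Y_1+\pi Y_2)$. Both $I(X;\Theta\mid\Theta_0)$ and $I(X;Y^+\mid\Theta)$ are at most $I(X;Y_1,Y_2\mid\Theta_0)\le2I(X;Y)$. Since $Y_1+Y_2=(X+Y_1)+(X+Y_2)$, we also have
\[
I(X;\pi X+Y^+\mid\Theta)\le I(X;X+Y_1,X+Y_2\mid\Theta_0)\le2I(X;X+Y).
\]
Finally $H(Y^+\mid\Theta)\le H(Y^+\mid X,\Theta)+2\rho$. Replacing $\delta$ by $\delta/7$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{measure}(ii)]
If $\eta=1$ then $\omega$ is a point mass, so suppose $\lambda=\log(1/\eta)>0$. Apply Proposition \ref{key} with $\sigma=\eps\lambda/4$ and $B=4^s$, where the integer $s$ is chosen below. Thus $L=(2+\eps/2)\lambda$. By Lemma \ref{basic}(c), some pair $(X,Y)=(X_i,S_{i-1})$ has
\[
\rho:=\rho(X,Y)\le2L4^{-s},\qquad D:=H(Y)\le2Lk\le2Lm(100/\eps^2)^{C_1}4^{C_1s}.
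\]
Fix $\delta=4^{-C_1}/2$, so that the constant $K$ of Lemma \ref{shrink} is absolute. Apply that lemma $s$ times. Each application is made to the pair $(\pi_VX,Y^+)$ produced by the previous one, separately for each value of the variables $\Theta$ obtained so far. After $j$ rounds the average value of $\rho$ is at most $2^j\rho$. By induction, the average entropy of the second variable is at most $\delta^jD+K2^j\rho$.

Now let $\Theta$ collect all the conditioning, and let $V$ be the kernel of the total quotient map. Summing over the rounds gives
\[
I(X;\Theta)\le C2^s\rho,\qquad\Ex\dim V\le C(D+2^s\rho).
\]
Any pair satisfies $H(X)\le H(Y)+H(X+Y)\le2H(Y)+\rho(X,Y)$. For the final pair this reads $H(\pi_VX\mid\Theta)\le2\delta^sD+C2^s\rho$. So the random coset $\cA=X+V$ has
\[
I(X;\cA)\le2\delta^sD+C2^s\rho\le(2m/\eps)^C2^{-s}\lambda.
\]
Choose the least $s$ for which the right side is at most $\eps\lambda/4$. Then $\Ex\dim V\le R$ for some $R=(2m/\eps)^C\lambda$. Given $\cA$, the variable $X$ lies in $\cA$, and hence
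\[
\Ex\log\frac1{\omega(\cA)}\le\KL(\mu\|\omega)+I(X;\cA)\le(2+3\eps/4)\lambda.
\]
Some outcome therefore has $\log(1/\omega(\cA))+\eps\lambda\dim V/(4R)\le(2+\eps)\lambda$. It satisfies $\omega(\cA)\ge\eta^{2+\eps}$ and $\dim V\le12R/\eps$.
\end{proof}

\section{Decorrelation}\label{decorrelation}

We return to a general group, and to a set $\Delta$ of size $M\ge2$. The aim of this section is to turn its energy into a statement about two nearly independent variables. From here on, entropies are taken to base $M$. Put
\[
e_k=\frac1k\log_ME_{2k}(\Delta).
\]
This sequence is nondecreasing and lies in $[1,2]$.

\begin{lemma}\label{pair}
Let $\eps>0$ and $\theta\ge1$. For every $m$ there is a pair $(X,Y)$, with $X\in\Delta$ and $H(Y)\le C_{\eps,\theta}\,m$, such that
\[
H(X)+H(X\mid X+Y)-\theta I(X;Y)\ge e_m-\eps.
\]
\end{lemma}

\begin{proof}
For a tuple in $\Delta$ put $G=2H(\bX)-h$. By \eqref{double}, a tuple of length $k$ has $G\le ke_k$. Equality holds for the first half of a uniformly random solution counted by $E_{2k}(\Delta)$.

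Put $J=\lceil(8+4\theta)/\eps\rceil$ and $\delta=\eps2^{-J-2}$. Among the numbers $k=2^{J+i}m$ with $0\le i\le1/\delta$, there is one with $e_{2k}\le e_k+\delta$. Take a tuple of this length with $G=ke_k$, and let $G_n$ be the value of $G$ for its first $n$ coordinates. Lemma \ref{reflect}, with $a=2$ and $b=1$, gives
\[
G_n\ge2ke_k-(2k-n)e_{2k}\ge n(e_m-\eps/2)\qquad(2^{-J}k\le n\le k).
\]
The numbers $u_n=H(X_{\le n})/n$ lie in $[0,1]$, so some $n\in\{k/2,k/4,\dots,k/2^J\}$ has $u_n-u_{2n}\le1/J$. Condition $(X_1,\dots,X_n)$ on $\Theta=(X_{n+1},\dots,X_{2n})$. By exchangeability,
\[
H(X_1\mid\Theta)\le u_n,\qquad H(X_{\le n}\mid\Theta)=n(2u_{2n}-u_n)\ge n(u_n-2/J).
\]
Hence $\Ex T'\le2n/J$ and $\Ex G'\ge G_n-4n/J$. Some conditioned tuple therefore has $G'-\theta T'\ge n(e_m-\eps)$. For this tuple, Lemma \ref{basic}(c) gives
\[
\sum_{i\le n}\big[H(X_i)+H(X_i\mid S_i)-\theta I(X_i;S_{i-1})\big]\ge G'-\theta T'.
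\]
Take $(X,Y)=(X_i,S_{i-1})$ for the best $i$. Then $H(Y)\le k$.
\end{proof}

\section{Alignment}\label{alignment}

In this section we prove Theorem \ref{pairs}. Think of the law of $X$ given $X+Y$ as a piece of $\Delta$. We choose $Y$ so that these pieces are as large as possible. The sum of many such pieces then has little entropy, which forces them to point in the same directions.

Fix a positive integer $N$, and put $\eps=1/N$ and $\theta_j=2^{N-j}N$ for $0\le j\le N$. Apply Lemma \ref{pair} with $\theta=\theta_0$. Let $\mu$ be the law of the resulting $X$, and let $D_0=O_\eps(m)$ be a positive integer bounding $H(Y)$. Put $D_{j+1}=ND_j(1+D_j)$ and
\[
\Phi_j=\sup\big\{H(X\mid X+Y)-\theta_jI(X;Y):\ X\text{ has law }\mu,\ H(Y)\le D_j\big\}.
\]
Then $0\le\Phi_0\le\dots\le\Phi_N\le1$, so we may fix $j<N$ with $\Phi_{j+1}\le\Phi_j+\eps$. Choose a pair $(X,Y)$ which comes within $\eps$ of $\Phi_j$, and write
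\[
\kappa=H(X\mid X+Y),\qquad\iota=I(X;Y),\qquad k=ND_j.
\]
We have $\theta_j\iota\le2$ and $\theta_j\ge2N$. Together with Lemma \ref{pair} and the recursion for $D_j$, this gives
\begin{equation}\label{data}
\iota\le\eps,\qquad H(\mu)+\kappa\ge e_m-2\eps,\qquad k\le(2m)^{C_\eps}.
\end{equation}

We build a Markov chain. Let $Y_0$ have the law of $Y$. For $i=1,\dots,k$, sample $X_i$ from the law of $X$ given $Y=Y_{i-1}$. Then sample $(X_i',Y_i)$ from the law of $(X,Y)$ given that $X+Y=X_i+Y_{i-1}$. Each of $(X_i,Y_{i-1})$ and $(X_i',Y_i)$ has the law of $(X,Y)$. Finally, independently for each $i$, sample $V_i$ from the law of $Y$ given $X=X_i$. Put
\[
A_i=X_i+V_i,\qquad S_i=X_1+\dots+X_i,\qquad S=S_k,\qquad V=V_1+\dots+V_k.
\]
Bold letters denote the corresponding sequences of length $k$.

\begin{lemma}\label{absorb}
We have $H(S\mid A_1,\dots,A_k)\le5\eps k$.
\end{lemma}

\begin{proof}
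Since $A_1+\dots+A_k=S+V$, the left side is at most
\begin{equation}\label{split}
H(S\mid S+V)=H(\bX\mid S+V)-H(\bX\mid S,V).
\end{equation}
The construction and the chain rule give
\[
H(\bX)\ge k(H(\mu)-\iota),\qquad I(\bX;\bV)\le k\iota,\qquad H(\bX,\bX'\mid Y_0)=k(H(\mu)-\iota+\kappa).
\]
For the first term of \eqref{split}, let $R_i=X_{i+1}+\dots+X_k+V$. Then $H(R_i)\le k(1+D_j)=D_{j+1}$, and
\[
\sum_iI(X_i;R_i)\le\sum_iI(X_i;X_{>i},\bV)=kH(\mu)-H(\bX\mid\bV)\le2k\iota.
\]
Each pair $(X_i,R_i)$ competes in the definition of $\Phi_{j+1}$, and $2\theta_{j+1}=\theta_j$. Therefore
\[
H(\bX\mid S+V)\le\sum_iH(X_i\mid X_i+R_i)\le k(\Phi_{j+1}+\theta_j\iota)\le k(\kappa+2\eps).
\]
For the second term, note that $S=X_1'+\dots+X_k'+Y_k-Y_0$. Hence
\[
H(\bX\mid S)\ge H(\bX\mid\bX',Y_0,Y_k)\ge H(\bX,\bX'\mid Y_0)-H(\bX')-H(Y_k)\ge k(\kappa-\iota)-D_j.
\]
Conditioning also on $V$ costs at most $I(\bX;\bV)$, so $H(\bX\mid S,V)\ge k(\kappa-3\eps)$.
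\end{proof}

For a probability measure $\nu$ on $Z$, put $\beta_\nu(z)=\sum_u\sqrt{\nu(u)\nu(u+z)}$. This lies in $[0,1]$ and measures how nearly $z$ is a period of $\nu$.

\begin{lemma}\label{periods}
There is a probability measure $\nu$, supported on at most $M^k$ points, such that
\[
\mathcal G=\{(x,x')\in\Delta^2:\beta_\nu(x-x')\ge M^{-2\sqrt\eps}\}
\]
has at least $\frac12M^{e_m-17\sqrt\eps}$ elements.
\end{lemma}

\begin{proof}
Put $f_i=H(S_i\mid A_1,\dots,A_i)$, so that $f_0=0$. By Lemma \ref{absorb}, some $i$ has $f_i-f_{i-1}\le5\eps$. Write
\[
X=X_i,\qquad A=A_i,\qquad U=S_{i-1},\qquad\Theta=(A_1,\dots,A_{i-1}).
\]
The variables $(U,\Theta)$, $Y_{i-1}$, $X$, $A$ form a Markov chain, so
\begin{equation}\label{near}
I(X,A;U,\Theta)\le\iota\le\eps.
\end{equation}
Consequently
\begin{equation}\label{gain}
I(X;X+U\mid A,\Theta)=f_i-f_{i-1}+I(U;X,A\mid\Theta)\le6\eps.
\end{equation}
Let $(\widetilde X,\widetilde U)$ be a conditionally independent copy of $(X,U)$ given $(A,\Theta,X+U)$. Recall that $H(X\mid A)=\kappa$. By \eqref{near}, \eqref{gain} and \eqref{data},
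\[
H(X,\widetilde X\mid\Theta)\ge H(X\mid\Theta)+H(X\mid A,\Theta,X+U)\ge(H(\mu)-\eps)+(\kappa-7\eps)\ge e_m-10\eps.
\]
The same two estimates give
\[
I(U;X,\widetilde X\mid\Theta)\le I(U;X,A\mid\Theta)+I(\widetilde X;X+U\mid A,\Theta)\le7\eps.
\]
By symmetry this bound also holds with $\widetilde U$ in place of $U$.

Let $\nu_\Theta$ be the law of $U$ given $\Theta$, which is also the law of $\widetilde U=U+X-\widetilde X$ given $\Theta$. By Jensen's inequality, any three probability measures satisfy
\[
\KL(r\|\nu)+\KL(r\|\nu')\ge-2\log_M\sum_u\sqrt{\nu(u)\nu'(u)}.
\]
Let $r$ be the law of $U$ given $(X,\widetilde X,\Theta)$, let $\nu=\nu_\Theta$, and let $\nu'(u)=\nu_\Theta(u+X-\widetilde X)$. The two relative entropies average to the two mutual informations just bounded. Thus
\[
\Ex\log_M\beta_{\nu_\Theta}(X-\widetilde X)\ge-7\eps.
\]
Put $s=\eps^{-1/2}$. By Jensen's inequality again,
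\[
\Ex\log_M\sum_{x,x'\in\Delta}\beta_{\nu_\Theta}(x-x')^s\ge H(X,\widetilde X\mid\Theta)+s\,\Ex\log_M\beta_{\nu_\Theta}(X-\widetilde X)\ge e_m-17\sqrt\eps.
\]
Fix a value of $\Theta$ for which the sum is at least $M^{e_m-17\sqrt\eps}$, and put $\nu=\nu_\Theta$. Pairs outside $\mathcal G$ contribute at most $1$ in total, and $\mathcal G$ contains the diagonal. So the sum is at most $2|\mathcal G|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{pairs}]
Let $\omega$ be the law of $x-x'$ for a uniformly random $(x,x')\in\mathcal G$. The function $\varphi=|\widehat{\sqrt\nu}|^2$ has integral $1$, is at most $M^k$, and has Fourier coefficients $\beta_\nu$. By \eqref{holder},
\[
M^{-2\sqrt\eps}\le\sum_z\omega(z)\beta_\nu(z)\le\int|\widehat\omega|\varphi\le M^{\eps/2}\|\widehat\omega\|_{2kN}.
\]
So Theorem \ref{measure} applies with $\eta=M^{-3\sqrt\eps}$, and with $kN$ in place of $m$. In a general group we use part (i). In $\F_2^n$ we use part (ii) with exponent $3$, and take the linear span of the affine subspace. By \eqref{data}, in each case we get a set $W$ of the required dimension, and $\omega(W)\ge\eta^3/21$. Hence
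\[
P(W)\ge|\mathcal G|\,\omega(W)\ge\tfrac1{42}M^{e_m-26\sqrt\eps}.
\]
Since $M^{e_m}=E_{2m}(\Delta)^{1/m}$ and $\eps=1/N$ is as small as we please, the theorem follows.
\end{proof}

\end{document}
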